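# Edit Distance Search: Constant Factors for Short Strings, Logarithmic Factors for Trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Abboud, Bringmann, Khoury, and Zamir introduced short cycle removal to prove lower bounds for graph problems. We adapt their sampling of dense pieces for one step in designing algorithms for similarity search among $n$ strings, or $n$ ordered labeled trees, of size at most $d$.

- **Closest pair.** Can the closest pair under edit distance be approximated within a constant factor in truly subquadratic time? This was open even for $d=\operatorname{polylog} n$, where the known hardness results already apply. We answer positively in that regime, for both strings and trees, in time $n^{1.999}\operatorname{polylog} n$. For every $d=n^{o(1)}$ tending to infinity, our factor is $o(\log d)$. This is below the distortion of any embedding of edit distance into $\ell_1$.

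- **Nearest neighbor search.** We give an $O(\varepsilon^{-1}\log d)$-approximate data structure with preprocessing time $n^{1+\varepsilon}\operatorname{poly}(d)$ and query time $n^{\varepsilon}\operatorname{poly}(d)$. For strings, the previous factor was $\operatorname{poly}(\log d)$. For tree edit distance, we know of no earlier subpolynomial factor.

## 1 Introduction

A basic goal of similarity search is to find close pairs among $n$ objects without comparing all of them. For Hamming and Euclidean distances, locality-sensitive hashing achieves this for every constant approximation factor larger than one [IM98]. Edit distance is much less understood. Consider the following two questions, in which every object has size at most $d$.

**Open Question 1.1 (Closest Pair).** *Can the closest pair among $n$ strings under edit distance be $O(1)$-approximated in $n^{2-\Omega(1)}\operatorname{poly}(d)$ time? What if $d=\operatorname{polylog} n$?*

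Indyk [Ind04] obtained constant factors with a data structure of size $n^{d^{\beta}}$, for any constant $\beta>0$. This is superpolynomial even for polylogarithmic $d$. With polynomial resources, the best factor was for a long time the $2^{O(\sqrt{\log d\log\log d})}$ of Ostrovsky and Rabani [OR07]. Andoni and Shekel Nosatzki [AN25] reduced it to $\operatorname{poly}(\log d)$.

On the other side, Rubinstein [Rub18] ruled out a $(1+o(1))$-approximation for the bichromatic problem in truly subquadratic time, under the Orthogonal Vectors Conjecture. His strings have polylogarithmic length, and he pointed out how far the algorithms are from his bound.

**Open Question 1.2 (Trees).** *Is there a nearest neighbor data structure for tree edit distance with polynomial space, sublinear query time, and approximation factor $d^{o(1)}$?*

The known reduction from trees to strings loses a factor $O(d^{3/4})$, even for bounded degrees [AFT10]. Polylogarithmic embeddings are known for a different distance, in which moving a whole subtree is a single operation [GK05].

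**The Embedding Barrier.** The standard approach is to embed edit distance into $\ell_1$ and then apply hashing. It cannot answer Question 1.1, because every such embedding has distortion $\Omega(\log d)$ [KR09]. A negative answer faces a barrier too: the triangle inequality prevents gadget reductions from establishing hardness for factors above $3$ [Rub18]. The obstruction is a zigzag through three close pairs, much like the one that motivated short cycle removal [ABKZ22].

Our algorithms resemble that technique. Its principle is that an instance either contains a dense piece, which can be found and removed, or is sparse enough for random slicing and a filtering of false positives. In Section 6.1 we borrow the idea of finding a dense piece by sampling, rather than the theorems of [ABKZ22], and our results are unconditional.

### 1.1 First Result: Removing Dense Pieces

Throughout, edit operations have unit cost and the alphabet has size $d^{O(1)}$. Our first theorem answers Question 1.2.

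**Theorem 1.3 (Nearest Neighbor Search).** *Let $\varepsilon>0$ be a constant. A set of $n$ strings, or of $n$ ordered labeled trees, of size at most $d$ can be preprocessed in $n^{1+\varepsilon}d^{O(1/\varepsilon)}$ time and space. Given any query of size at most $d$, the data structure returns an $O(\varepsilon^{-1}\log d)$-approximate nearest neighbor, with high probability, in $n^{\varepsilon}d^{O(1/\varepsilon)}$ time.*

For strings, this sharpens the polylogarithmic factor of [AN25] to a single logarithm. The logarithm counts the levels of a recursive decomposition. Going below it requires handling many levels at once.

### 1.2 Second Result: Removing Most 4-Cycles

Our main result does this when the queries are given in advance.

**Theorem 1.4 (Batched Nearest Neighbors).** *Let $P$ and $Q$ be sets of $n$ strings, or of $n$ ordered labeled trees, of size at most $d$. In $n^{1.999}\operatorname{poly}(d)$ time we can find, with high probability, a $c$-approximate nearest neighbor in $P$ for every member of $Q$, where*

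$$c=O\!\left(1+\frac{\log d}{\log(2+\log n/\log d)}\right).$$

**Corollary 1.5 (Constant-Factor Closest Pair).** *Let $a\ge1$ be a constant and $d\le(\log n)^a$. Both the bichromatic and the monochromatic closest pair, under string or tree edit distance, can be $O(a)$-approximated in $n^{1.999}\operatorname{polylog} n$ time. For strings, the factor is at most $12a+13$.*

This settles Question 1.1 for polylogarithmic lengths. It does not settle it for all lengths. For $d\le 2^{(\log n)^{0.99}}$ we obtain $O(1+\log d/\log\log n)$, and for unbounded $d=n^{o(1)}$ we obtain $o(\log d)$.

## 2 Technical Overview

We describe the ideas for strings. Cut every data string into blocks of length $1,2,4,\ldots,d$, one length per *level*. For each level we build a small *codebook* of strings that approximate its blocks.

For a data string $x$ and a query $y$, we aim for one of two outcomes. Either the search discovers $x$ directly, or $x$ is close to a codeword of the top level. In the second case, one stored neighbor per codeword supplies a good answer.

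**Structure vs. Randomness: Popular Codewords.** Given a codebook of size $K$, its $K^2$ concatenations approximate the next level with no additional error. We can only keep $K$ of them. A candidate that would improve the approximation of many blocks identifies a dense piece, so we keep it. When no dense piece remains, each discarded candidate would have helped only a few blocks.

Suppose that discarding candidates costs a block $u$ much more than its distance to some substring $v$ of the query. Then any good codeword for $v$ would have helped $u$. The query therefore finds $u$ in a short list. If this never happens to a block of $x$, each level adds only $O(\operatorname{dist}(x,y))$ error. The errors add up to a factor $O(\log d)$.

**Skipping Levels.** To merge $b$ blocks at once, we cannot inspect all $K^b$ candidates. Instead, we take candidates from a random sample of the data. A tuple of blocks is either well approximated by a sampled tuple, or is dissimilar to almost all other tuples.

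In the second case, we guess the corresponding query substrings and their errors. There are $d^{O(b)}$ guesses, so we can afford $b=\Theta(\log n/\log d)$. What remains is a join problem. Each data tuple requires a list of simple tests, and almost every two data tuples have contradictory requirements.

**Removing 4-Cycles.** We represent the join by a weighted complete bipartite graph in which all wanted pairs have the same positive weight. Because most rows contradict each other, a large weighted count of 4-cycles reveals a dense piece in a region containing no wanted pair. We find such a piece by sampling and subtract it. After a small number of removals, the weight matrix has low rank and most of its entries are small. Rectangular matrix multiplication then locates the wanted pairs, together with few false positives.

**A road-map for the proofs.** Section 4 isolates the properties of edit distance that we use. Section 5 proves Theorem 1.3, and Section 6 proves Theorem 1.4 and its corollary. The decomposition of trees is in Appendix A.

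## 3 Further Related Work

The closest earlier algorithms are [Ind04] and [AN25]. In particular, splitting a string into blocks and enumerating their alignments goes back to [Ind04]. Errors that accumulate additively over a hierarchy of blocks appear in the edit distance algorithm of Andoni, Krauthgamer, and Onak [AKO10]. Extracting dense clusters before hashing is central to data-dependent hashing [AR15].

Several of our tools are borrowed. The clusters in Section 5 are those of Thorup and Zwick [TZ01]. Our slicing uses MinHash [Bro97], with a telescoping analysis in the style of Mendel and Naor [MN07]. In Section 6, the threshold tests resemble Indyk's separators [Ind01], the potential argument follows Frieze and Kannan [FK99], and aggregation with random signs is due to Valiant [Val15]. The tree decomposition is a variant of top trees, as used in [BGLW15].

The 3SUM and APSP conjectures, on which several lower bounds of [ABKZ22] rest, were recently refuted [AV26]. Neither those conjectures nor their refutations are used here.

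## 4 Preliminaries

We work on a word RAM and assume $d\ge2$. For a set $Z$, write $\operatorname{dist}(u,Z)=\min_{z\in Z}\operatorname{dist}(u,z)$. The input strings or trees are called *objects*.

**Definition 4.1 (Decomposition).** A *$(\Delta,h)$-decomposition*, where $2^h\le\Delta$, is a metric space of *blocks* that contains the objects, has integer distances at most $\Delta$, and satisfies the following.

- **(D1)** There are at most three binary operations on blocks. Each satisfies
$$\operatorname{dist}(u\circ v,\,u'\circ v')\le\operatorname{dist}(u,u')+\operatorname{dist}(v,v').$$

- **(D2)** Every object is the root of a complete binary tree of blocks of depth $h$. Each inner block is obtained from its two children by an operation. The leaves belong to a fixed set $Z_0$ of at most $\Delta$ blocks. *Level $j$* consists of the blocks at height $j$.

- **(D3)** Every object $y$ has a set $W(y)$ of at most $\Delta$ blocks, called *windows*. Put $e_y(u)=\operatorname{dist}(u,W(y))$. For every object $x$ and every level $j$,
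$$\sum_{u\text{ on level }j\text{ of }x}e_y(u)\le\operatorname{dist}(x,y).$$

The trees and windows must be computable in $\operatorname{poly}(\Delta)$ time. So must operations and distances, for windows and for blocks built from $Z_0$ in at most $h$ rounds of operations.

**Lemma 4.2.** *String and tree edit distance have $(d^{O(1)},O(\log d))$-decompositions. For strings, one can take $h=\lceil\log_2 d\rceil$.*

*Proof for strings.* Blocks are strings, with edit distance truncated at a sufficiently large $\Delta=d^{O(1)}$. The operation is concatenation, and $Z_0$ consists of the symbols and the empty string. The tree of an object is obtained by repeated halving. The windows of $y$ are its substrings.

The blocks on one level partition $x$. An optimal alignment cuts $y$ into corresponding substrings whose distances to these blocks sum to at most $\operatorname{dist}(x,y)$. This gives (D3). ∎

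Trees are treated in Appendix A. We also need the following result.

**Theorem 4.3 (Coppersmith [Cop82]).** *If $R\le N^{0.17}$, an $N\times R$ matrix and an $R\times N$ matrix with $O(\log N)$-bit integer entries can be multiplied in $N^{2+o(1)}$ time.*

## 5 Removing Dense Pieces

Lemma 5.1 shrinks a codebook so that all remaining clusters are small. Lemma 5.2 shows that a query can reach any block that is seriously harmed by the shrinking. We then apply both lemmas on every level.

### 5.1 Dense Piece Removal

Let $U$ be a multiset of blocks and $Y$ a nonempty set of candidate codewords. Given a nonempty $Z\subseteq Y$, define the *cluster* of $z\in Y$ and the *loss* of $u\in U$ by

$$C(z)=\{u\in U:\operatorname{dist}(u,z)<\operatorname{dist}(u,Z)\},\qquad \ell(u)=\operatorname{dist}(u,Z)-\operatorname{dist}(u,Y).$$

**Lemma 5.1.** *For any integer $K\ge1$, in $|U||Y|K\operatorname{poly}(\Delta)$ time we can find $Z\subseteq Y$ with $1\le|Z|\le K$ such that every cluster has size at most $\Delta|U|/K$.*

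*Proof.* Start with any one codeword. As long as some cluster $C(z)$ is larger than $\Delta|U|/K$, add $z$ to $Z$. The sum $\sum_{u\in U}\operatorname{dist}(u,Z)$ starts at no more than $\Delta|U|$. Distances are integers, so each addition decreases it by more than $\Delta|U|/K$. Hence there are fewer than $K$ additions. ∎

For a block $w$ and $t\ge0$, let

$$A_w(t)=\{z\in Y:\operatorname{dist}(w,z)\le\operatorname{dist}(w,Y)+t\}.$$

This set is never empty. If $t<\ell(u)$, then $u\in C(z)$ for every $z\in A_u(t)$.

**Lemma 5.2.** *Let $u\in U$, let $v$ be a block, and put $D=\operatorname{dist}(u,v)$.*

1. *If $\ell(u)>2D$, then $u\in C(z)$ for every $z\in Y$ nearest to $v$.*
2. *If $\ell(u)>2kD$ for an integer $k\ge1$, then there is an integer $0\le t<\ell(u)$ with the following property. In a uniformly random ordering of $Y$, the sets $A_u(t)$ and $A_v(t)$ have the same first element with probability at least $|Y|^{-2/k}$.*

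*Proof.* The triangle inequality gives $A_v(t)\subseteq A_u(t+2D)$ and $A_u(t)\subseteq A_v(t+2D)$ for all $t\ge0$. Taking $t=0$ proves the first claim.

For the second, put $a_i=|A_u(2Di)|$. At $t=2Di$, where $1\le i\le k$, the first elements coincide with probability

$$\frac{|A_u(t)\cap A_v(t)|}{|A_u(t)\cup A_v(t)|}\ge\frac{a_{i-1}}{a_{i+1}}.$$

The product of these $k$ lower bounds is $a_0a_1/(a_ka_{k+1})\ge|Y|^{-2}$. One of them is therefore at least $|Y|^{-2/k}$. ∎

The top codebook is used as follows.

**Observation 5.3.** *Suppose that every $z\in Z$ stores an object of $P$ nearest to it. For every $x\in P$ and every query $y$, some stored object is within distance $\operatorname{dist}(x,y)+2\operatorname{dist}(x,Z)$ of $y$.*

Indeed, take $z$ nearest to $x$. Its stored object is at least as close to $z$ as $x$ is.

### 5.2 Random Slicing: A Proof of Theorem 1.3

Set

$$k=\lceil1/\varepsilon\rceil,\qquad K=\lceil\Delta^2n^\varepsilon\rceil,\qquad T=\lceil10(3K^2)^{2/k}\ln n\rceil.$$

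**Preprocessing.** The data structure is a tree. Each node is responsible for a set $P$ of $m$ objects. If $m\le n^\varepsilon$, the node stores them all and is a leaf. Otherwise, it does the following for $j=1,\ldots,h$.

1. Let $Y_j$ consist of all blocks $z\circ z'$ with $z,z'\in Z_{j-1}$, over all operations. Then $|Y_j|\le3K^2$.
2. Apply Lemma 5.1 to $Y_j$ and the multiset of level-$j$ blocks of $P$, obtaining $Z_j$. There are at most $m\Delta$ such blocks, so each cluster has size at most $m/n^\varepsilon$.
3. Draw $T$ independent orderings of $Y_j$. For each ordering and each $t\in\{0,\ldots,\Delta\}$, create a bucket for every $z\in Y_j$. Put $x$ in this bucket if it has a level-$j$ block $u\in C(z)$ for which $z$ is the first element of $A_u(t)$.

Each nonempty bucket becomes a child, built with fresh randomness. Finally, the node stores an object of $P$ nearest to each $z\in Z_h$.

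A child has at most $m/n^\varepsilon$ objects, so the depth is at most $k$.

**Query.** At every visited node, compare $y$ with the stored objects. For each level, ordering, threshold $t$, and window $v\in W(y)$, visit the bucket indexed by the first element of $A_v(t)$. Return the closest object seen.

**Correctness.** Let $x$ be a nearest neighbor of $y$, and consider a visited node containing $x$. At a leaf, we find $x$. At an inner node, there are two cases.

Suppose that some block $u$ of $x$, on a level $j\ge1$, has $\ell(u)>2k\,e_y(u)$. Apply Lemma 5.2(2) to a window attaining $e_y(u)$. With probability at least $1-n^{-10}$, one of the $T$ orderings leads the query to a child containing $x$.

Otherwise, every such block has $\ell(u)\le2k\,e_y(u)$. For a level-$j$ block $u=u_1\circ u_2$, (D1) gives

$$\operatorname{dist}(u,Z_j)=\operatorname{dist}(u,Y_j)+\ell(u)\le\operatorname{dist}(u_1,Z_{j-1})+\operatorname{dist}(u_2,Z_{j-1})+2k\,e_y(u).$$

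Level-zero blocks lie in $Z_0$. Summing over the tree of $x$ and using (D3), we get $\operatorname{dist}(x,Z_h)\le2kh\operatorname{dist}(x,y)$. By Observation 5.3, this node supplies a $(1+4kh)$-approximation.

The first case can occur at most $k$ times in succession, so the failure probability is at most $kn^{-10}$.

**Running time.** At a node, each object enters at most $\beta=h(\Delta+1)T\Delta$ children. A query visits at most $\beta$ children. The work at the node is $\beta\operatorname{poly}(K)$ per object or per visit. Since

$$\beta^k\le K^4(\Delta\log n)^{O(k)},$$

preprocessing takes $n^{1+O(\varepsilon)}\Delta^{O(1/\varepsilon)}$ time, and a query takes $n^{O(\varepsilon)}\Delta^{O(1/\varepsilon)}$ time. Rescaling $\varepsilon$ and applying Lemma 4.2 proves the theorem. ∎

## 6 Removing Most 4-Cycles

Section 6.1 solves the join problem from the overview. Section 6.2 uses it to cross many levels for the price of one.

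### 6.1 A Join with Conflicting Rows

Consider a set of rows, a set of columns, and a family of *tests*. Each test $H$ is a subset of the columns, and the tests come in complementary pairs $H,\bar H$. Each row *requires* some of the tests.

A column is *incident* to a row if it belongs to every test required by that row. Two rows *conflict* if one requires a test and the other requires its complement.

**Lemma 6.1.** *Suppose there are at most $N$ rows, at most $N$ columns, and at most $N^{1/100}$ tests. If at most $N^{19/10}$ ordered pairs of rows do not conflict, then all incident pairs can be listed, with high probability, in expected time $O(N^{2-1/80})$.*

We may assume that there are exactly $N$ rows and columns. To arrange this, add the empty test and the full test, and let every row require the latter. Pad with rows that require both, and with copies of columns. The new rows conflict with all rows.

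Let $S\le N^{1/100}+2$ be the number of tests, and put $\mu=N^{-1/10}$. For a real $N\times N$ matrix $M$, write $M_p$ for row $p$. Inner products are averages over the columns. Define

$$\Psi=\mathbb E_p\|M_p\|^2,\qquad m=\mathbb E_{p,q}M(p,q).$$

The quantity $\mathbb E_{p,p'}\langle M_p,M_{p'}\rangle^2$ is the normalized weighted count of 4-cycles in $M$, including degenerate ones.

**A removal step.** Choose a row $p'$ with probability proportional to $\|M_{p'}\|^2$, and choose a test $H$ uniformly. Let $v=M_{p'}\mathbf 1_H$. For every row $p$ that requires $\bar H$, set

$$M_p\leftarrow M_p-\frac{\langle M_p,v\rangle}{\|v\|^2}\,v.$$

If $M=0$ or $v=0$, do nothing.

This step subtracts a matrix of rank at most one. It changes no incident entry, because the columns incident to an updated row lie in $\bar H$, where $v$ vanishes. It also increases no row norm. Let $G$ denote the expected decrease in $\Psi$.

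**Lemma 6.2.** *For every matrix $M$,*

$$2m\le G+2\mu^{1/4}\Psi^{1/2}+3(S\Psi)^{1/3}.$$

*Proof.* An updated row loses $\langle M_p,v\rangle^2/\|v\|^2$ in squared norm, and $\|v\|\le\|M_{p'}\|$. Averaging over the choice of $p'$ and $H$ gives

$$S\Psi G\ge\mathbb E_{p,p'}\sum_{H:\ p\text{ requires }\bar H}\langle M_p,M_{p'}\mathbf 1_H\rangle^2. \tag{1}$$

Suppose that $p$ and $p'$ conflict, with $p$ requiring $\bar H$ and $p'$ requiring $H$. Then

$$\langle M_p,M_{p'}\rangle=\langle M_p,M_{p'}\mathbf 1_H\rangle+\langle M_{p'},M_p\mathbf 1_{\bar H}\rangle.$$

The square of the first term occurs in (1) for the pair $(p,p')$. The square of the second occurs for $(p',p)$. Thus the 4-cycles through conflicting rows satisfy

$$\mathbb E_{p,p'}\big[\mathbf 1_{\mathrm{conflict}}\langle M_p,M_{p'}\rangle^2\big]\le4S\Psi G.$$

The other pairs have density at most $\mu$, and $\mathbb E_{p,p'}\langle M_p,M_{p'}\rangle^2\le\Psi^2$. Applying Cauchy–Schwarz separately to the two kinds of pairs yields

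$$m^2\le\|\mathbb E_pM_p\|^2=\mathbb E_{p,p'}\langle M_p,M_{p'}\rangle\le\sqrt\mu\,\Psi+2\sqrt{S\Psi G}.$$

Hence $2m\le2\mu^{1/4}\Psi^{1/2}+2\sqrt2\,(S\Psi G)^{1/4}$. By the AM–GM inequality, $(S\Psi G)^{1/4}\le\big(3(S\Psi)^{1/3}+G\big)/4$, and the claim follows. ∎

*Proof of Lemma 6.1.* Start with $M=0$ and perform $R=\lceil S/\mu\rceil=O(N^{0.11})$ rounds. Each round first adds the all-ones matrix and then performs a removal step. At the end, every incident entry equals $R$. We store $M$ as a sum of at most $R+1$ rank-one matrices.

**Precision.** In a removal step, scale $v$ so that its largest absolute entry is $1$. This does not change the update. The coefficient of $v$ in row $p$ then has absolute value at most $\sqrt N\|M_p\|$. Round these coefficients and the entries of $v$ toward zero, to multiples of $2^{-\lceil5\log_2N\rceil}$.

Zeros remain zeros, so incident entries are preserved exactly. Inductively, all row norms are at most $2i$ after round $i$, and rounding changes each entry of an update by at most $N^{-3}$. It therefore adds at most $1$ to $\Psi$ per round. All numbers have $O(\log N)$ bits.

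A round, including the update of the row norms, takes $O(1)$ matrix–vector products in factored form. Thus all rounds together cost $O(NR^2)$ time.

**The final weight.** Let $\Psi_i$ be the value after round $i$. Let $\Psi'$ and $m'$ be the values just after the addition in that round. Then

$$\Psi'=\Psi_{i-1}+2m'-1,\qquad \Psi'\le2\Psi_{i-1}+2.$$

The term $-1$ pays for the rounding. Lemma 6.2 consequently gives

$$\mathbb E\Psi_i\le\mathbb E\Psi_{i-1}+\mathbb E\big[2\mu^{1/4}(\Psi')^{1/2}+3(S\Psi')^{1/3}\big].$$

Put $B=32\sqrt\mu R\ge1$. We show by induction that $\mathbb E\Psi_i\le iB$. The induction hypothesis implies $\mathbb E\Psi'\le2RB$. By Jensen's inequality and $S\le\mu R$, the increase is at most

$$2\mu^{1/4}(2RB)^{1/2}+3(2\mu R^2B)^{1/3}=\frac B2+\frac{3B}8\le B.$$

In particular, $\mathbb E\Psi_R\le32\sqrt\mu R^2$.

**Listing and filtering.** Partition the columns into groups of size at most $g=\lceil\mu^{-1/4}\rceil$, using $\lceil N/g\rceil$ groups. Give each column an independent random sign. For every row and group, compute the signed sum of the corresponding entries of $M$.

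This is a product of an $N\times(R+1)$ matrix and an $(R+1)\times\lceil N/g\rceil$ matrix. Split it into $O(g)$ instances of Theorem 4.3. The total time is $N^{2-1/40+o(1)}$.

Whenever a sum has absolute value at least $R$, check the row against every column of the group, in $O(gS)$ time. For an incident pair, flipping the sign of its column changes the sum by $2R$. The pair is therefore checked with probability at least $1/2$.

By Markov's inequality applied to the squared sums, the expected number of row–group pairs that we check is at most $N^2\,\mathbb E\Psi_R/R^2\le32\sqrt\mu N^2$. Their expected cost is

$$O(\sqrt\mu N^2gS)=O(N^{2-1/40+1/100}).$$

Repeating $O(\log N)$ times lists all incident pairs with high probability, within the claimed time. ∎

### 6.2 Skipping Levels: A Proof of Theorem 1.4

Let $\gamma=1/500$. If $\Delta>n^{\gamma/4}$, exhaustive search takes $\operatorname{poly}(\Delta)$ time, so assume otherwise. Let $b=2^s$ be the largest power of two with $\Delta^b\le n^\gamma$. Then

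$$s=\Omega\big(\log(2+\log n/\log d)\big).$$

Put $K=\lceil n^\gamma\rceil$ and $N=\lceil n^{1+\gamma}\rceil$.

We climb from level $0$ to level $h$ in $\lceil h/s\rceil$ phases. Each phase advances $s$ levels, except that the last may advance fewer and use a smaller $b$. A phase turns a codebook $Z_j$ of size at most $K$ into a codebook $Z_{j'}$ of size at most $K$. It also *marks* some pairs in $P\times Q$, whose distances we compute exactly.

Let $U$ be the multiset of level-$j'$ blocks of $P$. Each $u\in U$ has the form $\tau(u_1,\ldots,u_b)$, where the $u_i$ are its descendants on level $j$ and $\tau$ is one of at most $3^b\le n^\gamma$ patterns of operations. Define

$$\varphi(w)=\big(\operatorname{dist}(w,z)\big)_{z\in Z_j},\qquad \rho(u,u')=\sum_{i=1}^b\|\varphi(u_i)-\varphi(u'_i)\|_\infty.$$

By the triangle inequality, $\|\varphi(w)-\varphi(w')\|_\infty\le\operatorname{dist}(w,w')$.

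**Step 1: Sampling candidates.** Include each element of $U$ in a set $L$ independently with probability $n^{-0.89}$. Let $\sigma(u)=\min_{\lambda\in L}\rho(u,\lambda)$.

With high probability, $1\le|L|=O(n^{0.11}\Delta)$, and every $u\in U$ satisfies

$$\big|\{u'\in U:\rho(u,u')<\sigma(u)\}\big|=O(n^{0.89}\log n). \tag{2}$$

To see (2), order $U$ by $\rho$-distance from $u$. With high probability, one of the first $O(n^{0.89}\log n)$ elements is sampled.

Write $z(w)$ for a codeword of $Z_j$ nearest to $w$. Let $Y$ consist of the blocks $\tau(z(\lambda_1),\ldots,z(\lambda_b))$, over all $\lambda\in L$ and all patterns $\tau$.

Consider $u\in U$ and a sample $\lambda$ attaining $\sigma(u)$. With $\delta_i=\|\varphi(u_i)-\varphi(\lambda_i)\|_\infty$, we have

$$\operatorname{dist}(u_i,z(\lambda_i))\le\operatorname{dist}(\lambda_i,Z_j)+\delta_i\le\operatorname{dist}(u_i,Z_j)+2\delta_i.$$

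Using the pattern of $u$ and (D1), we obtain

$$\operatorname{dist}(u,Y)\le\sum_i\operatorname{dist}(u_i,Z_j)+2\sigma(u). \tag{3}$$

**Step 2: Joining the poorly approximated blocks.** For every vector $r\in\{0,\ldots,\Delta\}^b$, build the following instance of Lemma 6.1.

- The rows are the blocks $u\in U$ with $2\sum_i r_i<\sigma(u)$.
- The columns are the tuples $(y,v_1,\ldots,v_b)$ with $y\in Q$ and $v_1,\ldots,v_b\in W(y)$.
- For each $i\le b$, $z\in Z_j$, and $\theta\in\{0,\ldots,\Delta-1\}$, there are complementary tests $\operatorname{dist}(v_i,z)\le\theta$ and $\operatorname{dist}(v_i,z)>\theta$.
- Row $u$ requires the first test if $\theta\ge\operatorname{dist}(u_i,z)+r_i$. It requires the second if $\theta<\operatorname{dist}(u_i,z)-r_i$.

There are at most $N$ rows and $N$ columns. The number of tests is at most $2bK\Delta\le N^{1/100}$, for large $n$.

Suppose that $\operatorname{dist}(u'_i,z)-\operatorname{dist}(u_i,z)>2r_i$ for some $i$ and $z$. Then $u$ and $u'$ conflict at $\theta=\operatorname{dist}(u_i,z)+r_i$. Hence two rows that do not conflict satisfy $\rho(u,u')\le2\sum_ir_i<\sigma(u)$. By (2), there are at most $N^{19/10}$ such ordered pairs, and the lemma applies.

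For each listed incidence, mark the object containing $u$ together with the query $y$.

Now let $u$ be a block of $x$, and let $y$ be a query. Choose $r_i=e_y(u_i)$ and windows $v_i$ attaining these distances. If $2\sum_ir_i<\sigma(u)$, then $u$ is a row for this vector $r$, and the column $(y,v_1,\ldots,v_b)$ is incident to it. Ther efore, unless $(x,y)$ is marked,

$$\sigma(u)\le2\sum_i e_y(u_i). \tag{4}$$

**Step 3: Removing dense pieces.** Apply Lemma 5.1 to $U$ and $Y$, obtaining $Z_{j'}$. For each query $y$ and window $v\in W(y)$, find a codeword $z\in Y$ nearest to $v$. Mark $y$ together with every object that has a block in $C(z)$.

By Lemma 5.2(1), unless $(x,y)$ is marked, every level-$j'$ block $u$ of $x$ satisfies

$$\operatorname{dist}(u,Z_{j'})\le\operatorname{dist}(u,Y)+2e_y(u). \tag{5}$$

**Correctness.** After the last phase, find an object of $P$ nearest to each codeword of $Z_h$. For each query, return the closest among these objects and its marked partners.

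Let $x$ be a nearest neighbor of $y$. If $(x,y)$ is ever marked, the answer is exact. Otherwise, (3)–(5) give, in every phase,

$$\operatorname{dist}(u,Z_{j'})\le\sum_i\operatorname{dist}(u_i,Z_j)+4\sum_ie_y(u_i)+2e_y(u).$$

Sum this over the level-$j'$ blocks of $x$. By (D3), the total distance from the current blocks to the current codebook grows by at most $6\operatorname{dist}(x,y)$ per phase. It starts at zero. Observation 5.3 therefore gives the approximation factor

$$1+12\lceil h/s\rceil. \tag{6}$$

**Running time.** Computing $\sigma$, $Y$, the new codebook, and the nearest codewords of all windows takes $n^{1.2}\operatorname{poly}(\Delta)$ time per phase.

Step 2 makes at most $(\Delta+1)^b\le n^{2\gamma}$ calls to Lemma 6.1. Their expected total time is

$$O\big(n^{2\gamma}N^{2-1/80}\big)=O(n^{1.996}).$$

This also bounds the expected number of pairs that they mark.

In Step 3, each cluster has at most $n\Delta^2/K$ blocks, so we mark at most $n^{2-\gamma}\Delta^3$ pairs. Each marked pair costs $\operatorname{poly}(\Delta)$ time.

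Thus, conditioned on successful sampling in Step 1, the expected total time is $n^{1.998}\operatorname{poly}(\Delta)$. Stop a run that exceeds ten times this bound. Perform $O(\log n)$ independent runs and keep the best answer for each query. Together with Lemma 4.2 and (6), this proves the theorem. ∎

### 6.3 Consequences of Theorem 1.4

*Proof of Corollary 1.5.* For the bichromatic problem, return the best of the $n$ answers. For the monochromatic problem, number the objects and split them by each bit of their indices. One of these $O(\log n)$ splits separates the closest pair.

When $d\le(\log n)^a$, we have $s\ge(1-o(1))\log_2\log n$ and $h=O(a\log\log n)$, so (6) is $O(a)$. For strings, $h\le a\log_2\log n+1$. Hence $\lceil h/s\rceil\le a+1$ for large $n$, and (6) is at most $12a+13$. ∎

## 7 Open Questions

**Longer strings.** Is a constant factor possible in truly subquadratic time for all $d=n^{o(1)}$? The bottleneck in our algorithm is the enumeration in Step 2, which limits how many blocks a phase can merge.

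**Online queries.** Theorem 1.4 uses the whole query set, both to remove 4-cycles and to multiply matrices. Can a data structure with polynomial space and sublinear query time achieve a constant factor for strings of polylogarithmic length?

## Appendix A: Decomposing Tree Edit Distance

We prove Lemma 4.2 for trees.

**Blocks and distances.** A block is an ordered labeled forest that may also contain special leaves called *holes*. Write it as a balanced word. Each ordinary node contributes an opening and a closing parenthesis, and each hole contributes a symbol $\square$.

A *mapping* between two blocks pairs some of their ordinary nodes and all of their holes. The induced pairing of symbols must preserve their order. Its cost is the number of unpaired nodes plus the number of pairs with different labels.

Without holes, the minimum cost is the tree edit distance [Tai79]. With holes, it is still computable in polynomial time by [ZS89], using prohibitive costs for deleting, inserting, or relabeling a hole. Composing mappings proves the triangle inequality.

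Let $\operatorname{dist}$ be this minimum, truncated at a sufficiently large $\Delta=d^{O(1)}$. Blocks with different numbers of holes have distance $\Delta$.

**Property (D1).** For $i\in\{1,2,3\}$, let $u\circ_i v$ be the result of substituting $v$ for the $i$-th hole of $u$. If there is no such hole, the result is $u$.

Inequality (D1) is immediate when its right side is at least $\Delta$. Otherwise, a mapping from $u$ to $u'$ pairs their $i$-th holes, if present. Inserting a mapping from $v$ to $v'$ at this pair preserves the order, and the costs add.

**Property (D2).** To *split* a block $w$, choose a run of consecutive siblings together with their descendants. Call this forest $v$, and replace it by a hole to obtain $u$. Then $w=u\circ_i v$ for some $i$. Taking $v=w$ is a *trivial* split. In the arguments below, add a virtual root above the forest.

Suppose that $w$ has at most two holes and $s\ge3$ ordinary nodes. Choose a deepest node whose subtree has more than $2s/3$ ordinary nodes. The subtrees of its children have at most $2s/3$ ordinary nodes each, and at least $s/3$ in total. If one has at least $s/3$, take it as $v$. Otherwise, take the shortest initial run reaching $s/3$. Both resulting blocks have at most $2s/3$ ordinary nodes and at most three holes.

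If a resulting block has three holes, consider their lowest common ancestor. Either a child's subtree contains exactly two holes, or the holes lie below three different children. In both cases some run of children contains exactly two holes. Splitting off this run gives two blocks with two holes each.

Thus two levels of splits reduce the number of ordinary nodes by a factor $2/3$ and restore the bound of two holes. Using trivial splits where needed, we obtain a complete binary tree of depth $h=O(\log d)$. Its leaves have at most two ordinary nodes and two holes. There are $d^{O(1)}$ such blocks, and they form $Z_0$. Any block built from them in $h$ rounds has size $O(2^h)=d^{O(1)}$.

**Property (D3).** To form a window of $y$, choose between one and four disjoint, possibly empty intervals of its word, in order. Keep the nodes whose two parentheses both lie in the union of these intervals, and insert a hole between consecutive intervals. There are $O(d^8)$ windows.

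By induction on the splits, a block of $x$ with $c\le3$ holes consists of $c+1$ intervals of the word of $x$, separated by its holes. On each level, these intervals partition the word.

Fix an optimal mapping from $x$ to $y$. Let $f(g)$ be the last position of $y$ paired with a position at most $g$ in $x$, or zero if there is none. Send each interval $(g,g']$ to $(f(g),f(g')]$. Disjoint intervals have disjoint images, and a paired symbol lies in an interval exactly when its partner lies in the image.

For a block $u$ of $x$, let $v(u)$ be the window defined by the images of its intervals. A paired node belongs to $u$ exactly when its partner belongs to $v(u)$. Restricting the optimal mapping and pairing the holes in order therefore gives a mapping from $u$ to $v(u)$.

On one level, the blocks are node-disjoint, and so are their windows. Each unpaired node and each relabeling is charged at most once. Hence $\sum_u\operatorname{dist}(u,v(u))\le\operatorname{dist}(x,y)$, which proves (D3). ∎
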